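\documentclass[11pt]{amsart}

\usepackage{amsmath, amssymb, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{On Divisible and Homogeneous Groups of Intermediate Growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct two-generated torsion groups of intermediate growth that contain every finite group and in which every isomorphism between finite subgroups is induced by a conjugation. Such a group has exactly one conjugacy class of elements of each order, is the square of each of its non-trivial conjugacy classes, and is verbally complete. In particular, there exist infinite finitely generated amenable divisible groups. We also show that every finitely generated residually finite torsion group of subexponential growth embeds into one of these groups. The groups are limits of finite alternating groups, and some of them have solvable word and conjugacy problems.
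\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the extent to which amenability, and even subexponential growth, restricts the algebraic structure of a finitely generated group. We show that several properties, obtained so far for finitely generated groups by small cancellation theory, can be combined with intermediate growth. Among them are the existence of roots of all degrees and the conjugacy of all elements of the same order.

The first non-trivial finitely generated divisible group was constructed by Guba \cite{Guba}. Mikhajlovskii and Olshanskii \cite{MO} found finitely generated groups in which every non-trivial word map is surjective. Osin \cite{Osin} proved that every countable group embeds into a two-generated group whose elements of equal order are conjugate. These constructions give no control over amenability. Whether the classical finitely generated ``monsters'' have amenable counterparts is an old question, recorded by Sapir in \cite[Problem 1.2]{Sapir}.

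For simplicity, the most basic property of this kind, the answer came from topological dynamics. The commutator subgroup $[[T]]'$ of the topological full group of a minimal subshift is simple and finitely generated \cite{Matui}. Grigorchuk and Medynets \cite{GM} proved that it is a limit of finite groups and conjectured that it is amenable, which was confirmed by Juschenko and Monod \cite{JM}. Nekrashevych \cite{Nek} then constructed simple torsion groups of intermediate growth, and a finitely presented infinite simple amenable group has recently been announced \cite{OpenAI}. The groups of \cite{Matui} and \cite{Nek} are, however, far from those of Osin. They preserve a measure on a Cantor set and contain elements of order three whose supports have arbitrarily small measure. Hence they have infinitely many conjugacy classes of such elements, and they are not uniformly simple.

Let us call a group {\it homogeneous} if it contains every finite group and any two embeddings of the same finite group are conjugate. Among countable locally finite groups there is exactly one such group, the universal group of P.~Hall \cite{Hall}. Our main result (Theorem \ref{Main}) is that {\it there exist two-generated homogeneous torsion groups of intermediate growth}. As corollaries, we obtain groups of intermediate growth that (1) are divisible and, moreover, verbally complete; (2) have exactly one conjugacy class of elements of each order; and (3) satisfy $G=\mathcal C\cdot\mathcal C$ for every non-trivial conjugacy class $\mathcal C$. We know of no earlier infinite finitely generated amenable group with any one of these three properties.

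The groups are obtained by a Baire category argument in the space of marked groups. We start with a family of groups $W(X)$ of subexponential growth, indexed by finite sets $X$ and built from the first Grigorchuk group. Two isomorphic finite subgroups of $W(X)$ are usually not conjugate, since they act on $X$ with different numbers of fixed points. The main step (Theorem \ref{Approximation}) perturbs a marked group $W(X)$, keeping its short relations, into a group $W(X')$ in which all short non-trivial elements act {\it freely}. The points of $X'$ are orderings of a large finite set $Z$, and the generators act on them by ``gates'', each of which reads and permutes a bounded number of entries.

Several ingredients are borrowed. The growth estimate is an application of the inverted orbit method of Bartholdi and Erschler \cite{BE}. Markings of small growth on large groups go back to Wilson \cite{Wilson}; see \cite{SS} for recent results. Combining the conditions of two gates by a commutator in $\Alt(5)$ is Barrington's trick \cite{Barrington}, and generation by reversible gates is studied in \cite{BKS}. The passage from a regular representation to conjugacy is Hall's argument \cite{Hall}.

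In Section \ref{SectionProperties} we recall earlier results, state the main theorem, and derive its corollaries.

Section \ref{SectionLamps} introduces the groups $W(X)$ and studies their growth and their finite subgroups.

Section \ref{SectionGates} contains the approximation theorem.

Section \ref{SectionApplications} completes the proof of the main theorem and treats the word problem.

\section{Algebraic Properties of Homogeneous Groups}\label{SectionProperties}

A group $G$ is {\it divisible} if the equation $x^n=g$ has a solution for all $g\in G$ and $n\geq 1$. It is {\it verbally complete} if the equation $w(x_1,\ldots,x_m)=g$ has a solution for every $g\in G$ and every non-trivial element $w$ of a free group.

Fix a finitely generated free group $F$. A {\it marked group} is a group together with an epimorphism from $F$. Marked groups form a compact metrizable space \cite{Gr84}, in which a basic neighborhood of $G$ consists of the marked groups having the same relations of length at most $r$ as $G$. A finitely generated group is locally embeddable into finite groups (LEF) precisely when it is a limit of finite marked groups.

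The next theorem collects the closest earlier results. None of them is used in our proofs.

\begin{theorem}
(1) Up to isomorphism, there is exactly one countable locally finite homogeneous group \cite{Hall}.

(2) There are non-trivial finitely generated divisible groups \cite{Guba} and verbally complete groups \cite{MO}.

(3) Every countable group embeds into a two-generated group in which any two elements of the same order are conjugate \cite{Osin}.

(4) For a minimal subshift $T$, the group $[[T]]'$ is finitely generated and simple \cite{Matui}, is amenable \cite{JM}, is LEF, and contains all finite groups \cite{GM}.

(5) There are finitely generated simple torsion groups of intermediate growth \cite{Nek}.

(6) Every finitely generated residually finite amenable group embeds into a finitely generated simple amenable LEF group \cite{KS}.
\end{theorem}

The following theorem is proved in Section \ref{SectionApplications}. The group $H$ in it may be trivial.

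\begin{theorem}\label{Main}
Let $H$ be a finitely generated residually finite torsion group of subexponential growth. Then $H$ embeds into a two-generated group $G$ such that
\begin{enumerate}
\item[(i)] $G$ is a torsion group of intermediate growth;
\item[(ii)] every finite group embeds into $G$, and every isomorphism between finite subgroups of $G$ is induced by an inner automorphism of $G$;
\item[(iii)] $G$ is a limit of finite alternating groups in the space of marked groups.
\end{enumerate}
\end{theorem}

For a torsion group, property (ii) has many consequences.

\begin{proposition}\label{Consequences}
Let $G$ be a homogeneous torsion group.

(1) For every $n\geq 1$ the elements of order $n$ form one conjugacy class.

(2) Every countable locally finite group embeds into $G$. Furthermore, $G$ is the union of the conjugates of a subgroup isomorphic to $\mathbb Q/\mathbb Z$.

(3) The group $G$ is verbally complete and, in particular, divisible.

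(4) If $g\neq 1$, then every element of $G$ is a product of two conjugates of $g$. In particular, $G$ is simple.
\end{proposition}

\begin{proof}
(1) This is homogeneity for cyclic groups.

(2) Let $K\leq K'$ be finite groups. Any embedding of $K$ into $G$ extends to $K'$: embed $K'$ arbitrarily and then conjugate. Thus, an increasing union of a sequence of finite groups can be embedded step by step. A copy of $\mathbb Q/\mathbb Z$ contains elements of all orders, so it meets every conjugacy class.

(3) In view of (1), it suffices to find, for every $n$, a finite group in which $w$ takes a value of order $n$. Let $\gamma_c$ be the terms of the lower central series of the free group, and choose $c$ with $w\in\gamma_c\setminus\gamma_{c+1}$. The group $\gamma_c/\gamma_{c+1}$ is free abelian and central, and $w$ is the $d$-th power of a member of some basis of it, $d\geq1$. Factor out $\gamma_{c+1}$, the other members of this basis, and the $dn$-th power of the chosen one. We get a finitely generated nilpotent group in which $w$ has order $n$. This group is residually finite, so $w$ has order $n$ in one of its finite quotients.

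(4) Let $g$ have order $n\geq 2$. The identity is the product of $g$ and $g^{-1}$, which are conjugate. For $m\geq 2$, the elements $x$, $y$, $xy$ of the triangle group $\langle x,y\mid x^n,y^n,(xy)^m\rangle$ have orders $n$, $n$, $m$. The triangle group is linear, hence residually finite, so these orders are retained in a finite quotient. Embed this quotient into $G$ and apply (1).
\end{proof}

\begin{corollary}
There are continuum many pairwise non-isomorphic two-generated simple verbally complete groups of intermediate growth. In particular, infinite finitely generated amenable divisible groups exist.
\end{corollary}

\begin{proof}
There are continuum many possibilities for $H$ \cite{Gr84}, whereas a countable group has only countably many finitely generated subgroups. Groups of subexponential growth are amenable.
\end{proof}

The next result is also proved in Section \ref{SectionApplications}.

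\begin{theorem}\label{Decidable}
There is a two-generated group with properties (i)--(iii) of Theorem \ref{Main} whose word and conjugacy problems are solvable.
\end{theorem}

\begin{remark}
Our groups contain elements of all finite orders, so they have infinitely many conjugacy classes. We do not settle whether an infinite finitely generated amenable group can have bounded exponent or finitely many conjugacy classes. Nor does the proof give an explicit bound on the growth function that is valid at all scales.
\end{remark}

\section{Lamps and Finitary Permutations}\label{SectionLamps}

Groups act on the right, $g^h=h^{-1}gh$, and $[g,h]=g^{-1}h^{-1}gh$. For a set $Y$, we write $\Alt(Y)$ for the group of finitely supported even permutations of $Y$. For a group $M$, we write $M^{(Y)}$ for the group of finitely supported functions $Y\to M$. A perfect group acts on any finite set by even permutations; we use this without further comment.

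\begin{lemma}\label{Standard}
(1) If the sets $Y_1$ and $Y_2$ intersect and have at least three points each, then $\Alt(Y_1)$ and $\Alt(Y_2)$ generate $\Alt(Y_1\cup Y_2)$.

(2) If the supports of permutations $g$ and $h$ have exactly one common point $y$, then $[g,h]$ is a $3$-cycle on $\{y,yg,yh\}$.

(3) Let a finite group $E$ act freely on $Y$. Every subgroup of $M^{(Y)}\rtimes E$ that projects isomorphically onto $E$ is conjugate to $E$ by an element of $M^{(Y)}$.
\end{lemma}

\begin{proof}
The first two statements are elementary and well known. For (3), write the subgroup as $\{f_e e: e\in E\}$, and let $M^{(Y)}\rtimes E$ act faithfully on $Y\times M$ by $(y,m)\cdot fe=(ye,mf(y))$. Pick a point $y$ in each $E$-orbit and set $f(ye)=f_e(y)$. The function $f$ is finitely supported, and $ef=f\cdot f_ee$ for all $e\in E$.
\end{proof}

Let $\mathcal G$ be the first Grigorchuk group, acting on the binary rooted tree and on its boundary $\{0,1\}^{\mathbb N}$. Let $g_1,\ldots,g_4$ be its standard generating involutions, and let $\xi=111\ldots$ be the point fixed by three of them. We need the following facts.

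\begin{enumerate}
\item[(G1)] The group $\mathcal G$ is a torsion group of subexponential growth with solvable word problem \cite{Gr84}.

\item[(G2)] The orbit $\mathcal O$ of $\xi$ consists of all sequences with finitely many zeros. Its Schreier graph is a ray, so at most $n+1$ points lie within distance $n$ of $\xi$; see \cite{BE}.

\item[(G3)] There are constants $\kappa$ and $\alpha<1$ such that, for every word $w$ of length at most $n$ in the generators, $n\geq1$, the {\it inverted orbit} $\{\xi u: u\text{ is a suffix of }w\}$ has at most $\kappa n^\alpha$ points \cite[Section 4]{BE}.
\end{enumerate}

Set $A=\Alt(5)$. The group $\mathcal G^5\rtimes A$ acts faithfully on
$$\Theta=\{1,\ldots,5\}\times\mathcal O.$$
Let $o=(1,\xi)$. Put $A_0=A$, and for $j=1,\ldots,4$ let $A_j$ be the conjugate of $A$ by $(g_j,1,1,1,1)$. Denote the resulting isomorphisms $A\to A_j$ by $a\mapsto a^{(j)}$, and set
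$$L=\langle A_0,A_1,A_2,A_3,A_4\rangle.$$
The group $L$ is perfect. It contains $A$ and the elements $(g_j,g_j,1,1,1)$, so it is transitive on $\Theta$.

From now on we fix a finitely generated residually finite {\it perfect} torsion group $C$ of subexponential growth, possibly trivial, and we set $B=A\times C$.

\begin{definition}
Let $X$ be a finite set with at least five points, and let $\Omega=X\times\Theta$. The wreath product $R(X)=L^X\rtimes\Alt(X)$ is perfect and acts faithfully and transitively on $\Omega$. Set
$$D(X)=B^{(\Omega)}\times\Alt(\Omega),\qquad W(X)=D(X)\rtimes R(X).$$
Here $R(X)$ acts on $B^{(\Omega)}$ by permuting coordinates and on $\Alt(\Omega)$ by conjugation. The elements of $B^{(\Omega)}$ are called {\it lamp configurations}.
\end{definition}

Note that the two factors of $D(X)$ commute. The symbol $\Alt(X)$ always denotes the subgroup of $R(X)$ acting on the first coordinate of $\Omega$. We put
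$$W_C(X)=C^{(\Omega)}\rtimes\Alt(X),$$
and for a finite set $\Delta\subset\Omega$ we put $D_\Delta=B^\Delta\times\Alt(\Delta)$.

\begin{remark}\label{Generation}
The group $D(X)$ is generated by the $L^X$-conjugates of $D_{X\times\{o\}}$. For the lamps this is clear. The conjugates of $\Alt(X\times\{o\})$ are the alternating groups of the graphs of all functions $X\to\Theta$, and they generate $\Alt(\Omega)$ by Lemma \ref{Standard}(1). In particular, $W(X)$ is finitely generated.
\end{remark}

\begin{proposition}\label{Growth}
The group $W(X)$ is a torsion group of subexponential growth.
\end{proposition}

\begin{proof}
Both $D(X)$ and $R(X)$ are torsion groups, hence so is $W(X)$.

Set $Y=X\times\{1,\ldots,5\}$, so that $\Omega=Y\times\mathcal O$. It is enough to estimate the growth of the larger group $D(X)\rtimes(\mathcal G^Y\rtimes\Sym(Y))$. As generators we take $\Sym(Y)$, the generators of each factor of $\mathcal G^Y$, the group $\Alt(Y\times\{\xi\})$, and a fixed finite generating set of $B$ placed at each point of $Y\times\{\xi\}$. The group $\Sym(Y)$ permutes the other generators by conjugation.

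Take a word of length at most $n$. First move all letters from $\Sym(Y)$ to the left, and then all letters from $\mathcal G^Y$. We obtain an expression $\sigma\tau d$, where $\sigma\in\Sym(Y)$, the coordinates of $\tau\in\mathcal G^Y$ are given by words $w_y$ of length at most $n$, and $d\in D_\Delta$ for
$$\Delta=\{(y,\xi u): y\in Y,\ u\text{ is a suffix of }w_y\}.$$
The lengths of the lamp values of $d$ add up to at most $n$.

By (G3), $|\Delta|\leq m$, where $m=\lceil\kappa|Y|n^\alpha\rceil$. By (G2), there are at most $(|Y|(n+1)+1)^m$ possible sets $\Delta$. Given $\varepsilon>0$, choose $c_\varepsilon\geq1$ so that the ball of radius $k$ in $B$ has at most $c_\varepsilon e^{\varepsilon k}$ elements for every $k$. Then, for a fixed $\Delta$, there are at most
$$m!\,(n+1)^m\,c_\varepsilon^m\,e^{\varepsilon n}$$
possibilities for $d$. By (G1), there are $e^{o(n)}$ possibilities for $\sigma\tau$. Since $m\log n=o(n)$, the ball of radius $n$ has at most $e^{\varepsilon n+o(n)}$ elements.
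\end{proof}

The group $W(X)$ acts on $\Omega$, with lamp configurations acting trivially.

\begin{definition}
An element $g\in W(X)$ is {\it free} if for every $(x,\theta)\in\Omega$ the first coordinate of $(x,\theta)g$ is different from $x$.
\end{definition}

\begin{proposition}\label{FreeSubgroups}
Let $E\leq W(X)$ be a finite subgroup all of whose non-trivial elements are free.

(1) The group $E$ is conjugate in $W(X)$ to a subgroup of the locally finite group $\Alt(\Omega)\rtimes\Alt(X)$.

(2) If $2|E|$ divides $|X|$, then every isomorphism between subgroups of $E$ is induced by an inner automorphism of $W(X)$.
\end{proposition}

\begin{proof}
(1) An element of $D(X)$ moves finitely many points, and $\Theta$ is infinite. Hence $E$ acts freely on $X$ through the projection $W(X)\to\Alt(X)$. By Lemma \ref{Standard}(3), after a conjugation by an element of $L^X$, the image of $E$ in $R(X)$ lies in $\Alt(X)$. This image acts freely on $\Omega$. Applying the same lemma modulo $\Alt(\Omega)$, we remove the lamp configurations by conjugating with an element of $B^{(\Omega)}$. Notice that both conjugations take free elements to free elements.

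(2) By (1), we may assume that $E\leq\Alt(\Omega)\rtimes\Alt(X)$. Then $E$ has two free actions on $\Omega$: the given one, and the one through $\Alt(X)$. They agree outside a finite set $X\times\Theta_1$, which is invariant under both. Two free actions on the same finite set are conjugate. Thus, some finitely supported permutation $\rho$ of $\Omega$ conjugates $E$ into $\Alt(X)$. The permutation $\rho$ may be odd, but it normalizes $W(X)$ in the overgroup obtained by allowing all finitely supported permutations in $D(X)$. So, after applying an automorphism of $W(X)$, we may assume that $E\leq\Alt(X)$.

Identify $X$ with $E\times J$, where $E$ acts by right multiplication and $|J|$ is even. Let $\varphi:E_1\to E_2$ be an isomorphism between subgroups of $E$. Right multiplication by $e$ and right multiplication by $\varphi(e)$ are two free actions of $E_1$ on $E$, so they are conjugate by some $t\in\Sym(E)$. The permutation $t\times\mathrm{id}_J$ is even and induces $\varphi$.
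\end{proof}

\section{Gates and Permutations}\label{SectionGates}

In this section we introduce an auxiliary group $U(Z)$. We show that it maps onto a group $W(X)$ (Theorem \ref{Quotient}), and that every marked group $W(X)$ is approximated by groups $U(Z)$. Together these facts give Theorem \ref{Approximation}. A {\it tuple} always means an ordered tuple of distinct points.

\begin{definition}
Let $Z$ be a finite set with $|Z|\geq 60$. For each $30$-tuple $K$ in $Z$, take a copy $B_K=\{b_K:b\in B\}$ of the group $B$. Let $\Gamma(Z)$ be the quotient of the free product of these copies by the relations $[B_K,B_{K'}]=1$ for all disjoint $K$ and $K'$. Set
$$U(Z)=\Gamma(Z)\rtimes\Alt(Z),\qquad (b_K)^\sigma=b_{K\sigma}.$$
The elements $b_K$ are called {\it gates}. An element $\gamma\sigma$, with $\gamma\in\Gamma(Z)$ and $\sigma\in\Alt(Z)$, is {\it visible} if there is a point $z$ with $z\sigma\neq z$ such that $\gamma$ is a product of gates whose tuples avoid $z$.
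\end{definition}

Let $N=|Z|$, and fix a bijection $x_0:Z\to\mathbb Z/N$. We think of $Z$ as a set of {\it positions} and of $\mathbb Z/N$ as a set of {\it values}. The group $\Alt(Z)$ acts on bijections $x:Z\to\mathbb Z/N$ by the rule $(x\sigma)(z\sigma)=x(z)$. Denote the orbit of $x_0$ by $X_Z$, and call its points {\it frames}. Then $|X_Z|=N!/2$, and we regard $\Alt(Z)$ as a subgroup of $\Alt(X_Z)$. The even permutations of the values also act transitively on $X_Z$.

\begin{example}\label{Controlled}
Let $T=(z_1,\ldots,z_5)$ be a tuple of positions. For $a\in A$, let $\hat a_T\in\Alt(Z)$ be the permutation $z_i\mapsto z_{ia}$. Suppose that $Y\subset X_Z$ is invariant under all $\hat a_T$; for instance, $Y$ may be defined by a condition on the values outside $T$. Let $a_{T,Y}\in\Alt(X_Z)$ act as $\hat a_T$ on $Y$ and trivially elsewhere. For two such sets $Y$ and $Y'$ we have
$$[a_{T,Y},a'_{T,Y'}]=[a,a']_{T,Y\cap Y'}.$$
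Since $A$ is perfect, a group that contains $A_{T,Y}$ and $A_{T,Y'}$ also contains $A_{T,Y\cap Y'}$.
\end{example}

\begin{theorem}\label{Quotient}
There is an epimorphism $\Psi:U(Z)\to W(X_Z)$ with the following properties.
\begin{enumerate}
\item[(i)] Its restriction to $\Alt(Z)$ is the inclusion into $\Alt(X_Z)$.
\item[(ii)] Each $30$-tuple $K$ has an entry $p_K$ such that, for $c\in C$, the element $\Psi(c_K)$ is the lamp configuration equal to $c$ at the points $(x,o)$ with $x(p_K)=0$ and trivial elsewhere.
\item[(iii)] The image of every visible element is free.
\end{enumerate}
\end{theorem}

\begin{proof}
Write $X=X_Z$ and $\Omega=X\times\Theta$.

(a) {\it Elementary gates.} We define ten families of homomorphisms $B\to W(X)$, each depending on a tuple of positions. Below, $T$ is a $5$-tuple, $p$ and $q$ are single positions, and we list the image of $b=(a,c)\in A\times C$.

\begin{enumerate}
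\item[(E1)] For a tuple $(T,p,q)$: the permutation $a_{T,Y}$ with $Y=\{x:x(q)=x(p)+1\}$.
\item[(E2)] For a tuple $(T,p)$: the permutation $a_{T,Y}$ with $Y=\{x:x(p)=0\}$.
\item[(E3)] For a tuple $(T,p)$: the permutation $a_{T,Y}$ with $Y=\{x:x(p)=5\}$.
\item[(E4)] For a position $p$: the element of $L^X$ equal to $a^{(j)}$ at the frames with $x(p)=0$ and trivial at the other frames. This gives five families, $j=0,\ldots,4$.
\item[(E5)] For a position $p$: the lamp configuration equal to $b$ at the points $(x,o)$ with $x(p)=0$ and trivial elsewhere.
\item[(E6)] For a tuple $T$: the element of $\Alt(\Omega)$ that sends $(x,o)$ to $(x\hat a_T,o)$ if $0\in x(T)$ and fixes all other points.
\end{enumerate}

Conjugation by $\sigma\in\Alt(Z)$ takes an elementary gate to the gate of the same family on the tuple moved by $\sigma$.

We claim that {\it elementary gates on disjoint tuples commute.} A gate of type (E1)--(E3) permutes the values in its own tuple, by a rule that depends only on those values. So two such gates commute. Moreover, such a gate preserves the sets $\{x:x(p)=0\}$ and $\{x:0\in x(T)\}$ and commutes with $\hat a_T$, provided that $p$ and $T$ lie outside its tuple. Hence it commutes with the gates (E4)--(E6) on disjoint tuples. Finally, a gate of type (E4)--(E6) is supported over the set of frames in which the value $0$ occurs in its tuple. For disjoint tuples these sets of frames are disjoint. The claim follows.

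(b) {\it Definition of $\Psi$.} Cut each $30$-tuple $K$ into ten consecutive blocks, of lengths
$$7,\ 6,\ 6,\ 1,\ 1,\ 1,\ 1,\ 1,\ 1,\ 5,$$
one block for each family. Let $\Psi(b_K)$ be the product of the images of $b$ under the ten corresponding elementary gates. Define $\Psi$ on $\Alt(Z)$ by (i). By (a), all the relations of $U(Z)$ are respected. Property (ii) holds because only (E5) depends on $c$.

To check (iii), let $\gamma\sigma$ be visible, with the point $z$ as in the definition. Elementary gates on tuples avoiding $z$ do not change the value of a frame at $z$. So $\Psi(\gamma\sigma)$ takes $(x,\theta)$ to a point $(x',\theta')$ with $x'(z\sigma)=x(z)\neq x(z\sigma)$. Thus, $x'\neq x$.

(c) {\it The image $P$ of $\Psi$ contains all elementary gates.} Let $K$ and $K'$ agree on one block and have no other common entries. By (a), the commutator $[\Psi(b_K),\Psi(b'_{K'})]$ is the image of $[b,b']$ under the elementary gate on that block. It remains to recall that $B$ is perfect.

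(d) {\it The group $P$ contains $\Alt(X)$.} Fix a frame $x$ and a set $V$ of five consecutive values in $\mathbb Z/N$. Let $T$ list the positions $x^{-1}(V)$. The values outside $V$ are again consecutive, and at least one of $0$ and $5$ is among them. Therefore, the set $Y$ of frames that agree with $x$ outside $T$ is an intersection of sets of the kinds appearing in (E1)--(E3), with $p,q\notin T$. By Example \ref{Controlled}, $P$ contains $A_{T,Y}$. This group acts regularly on $Y=\{x\hat a_T:a\in A\}$ and fixes all other frames.

Repeat this with a set $V'$ of five consecutive values disjoint from $V$. The resulting set $Y'$ meets $Y$ only in $x$. By Lemma \ref{Standard}(2), for every $a\neq1$ the group $P$ contains a $3$-cycle that moves both $x$ and $x\hat a_T$. The frames $x\hat a_T$ are those obtained from $x$ by even permutations of the values in $V$. As $V$ varies, these permutations generate $\Alt(\mathbb Z/N)$, which is transitive on $X$. Lemma \ref{Standard}(1) now gives $\Alt(X)\leq P$.

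(e) {\it The map $\Psi$ is onto.} The set $X_p=\{x:x(p)=0\}$ has $|X|/N$ elements. Hence there is $\delta\in\Alt(X)$ such that $X_p\cap X_p\delta$ is a single frame. Take commutators of the gates of one of the families (E4), (E5) with the $\delta$-conjugates of the gates of the same family. Since $A$ and $B$ are perfect, we find in $P$ each group $A_j$ placed at a single frame, and the group $B$ placed at a single point $(x,o)$. Conjugating by $\Alt(X)$, we see that $P$ contains $L^X$ and $B^{X\times\{o\}}$.

The gates (E6) give a non-trivial element of the simple group $\Alt(X\times\{o\})$. Its conjugates by $\Alt(X)$ generate that group. By Remark \ref{Generation}, $P=W(X)$.
\end{proof}

We now come to the main technical result.

\begin{theorem}\label{Approximation}
Let $W(X)$ be marked by a free group $F$, and let $r,m\geq 1$. There are a finite set $X'$, with $|X'|$ divisible by $m$, and a marking of $W(X')$ by $F$ with the following properties.

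(1) A word of length at most $r$ that is trivial in $W(X)$ is trivial in $W(X')$. A word of length at most $r$ that is non-trivial in $W(X)$ represents a free, hence non-trivial, element of $W(X')$.

(2) Suppose that words $v_1,\ldots,v_q$ of length at most $r$ represent elements of $W_C(X)$. Then they represent elements of $W_C(X')$, and they satisfy exactly the same relations in $W(X)$ and in $W(X')$.

Furthermore, some marked finite alternating group has the same relations of length at most $r$ as $W(X)$.
\end{theorem}

\begin{proof}
Write $D=D(X)$ and $R=R(X)$. We construct a marking of a group $U(Z)$ and compose it with $\Psi$.

(a) {\it Choice of parameters.} Fix a point $\omega_0\in\Omega$ and a finite generating set of $R$. Let $\Delta_0\subset\Omega$ be a finite set, with at least three points, that contains $\omega_0$ and its images under these generators. Let $\Sigma$ be the ball of radius $r$ in $W(X)$. Increasing $r$, we may assume that $\Sigma$ contains the chosen generators of $R$, the group $\Alt(\Delta_0)$, and a generating set of the copy of $B$ at $\omega_0$.

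Choose a finite $\Alt(X)$-invariant set $\Delta\subset\Omega$ such that:
\begin{itemize}
\item for all $d\tau,\,d'\tau'\in\Sigma$, where $d,d'\in D$ and $\tau,\tau'\in R$, the elements $d$ and $\tau d'\tau^{-1}$ lie in $D_\Delta$;
\item for every $d\tau\in\Sigma$ with $\tau\neq 1$, there is $\omega\in\Delta$ with $\omega\tau\in\Delta\setminus\{\omega\}$.
\end{itemize}
Since $C$ is residually finite, there is a finite quotient $I=A\times C/C_0$ of $B$ in which all non-trivial lamp values of the elements of $\Sigma$ survive. Denote the quotient map by $b\mapsto\bar b$. As $|I|\geq 60$, we can fix distinct non-trivial elements $i_1,\ldots,i_{30}\in I$.

For $n\geq1$, set
$$\Omega_n=X\times\{1,\ldots,5\}\times\{0,1\}^n,\qquad Z=\Omega_n\times I.$$
The group $R$ acts transitively on $\Omega_n$. We let it act on $Z$ through the first coordinate, and we use the same letter for $\tau\in R$ and for its image in $\Alt(Z)$.

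For $\omega\in\Omega$, let $\omega_n\in\Omega_n$ be obtained by keeping the first $n$ letters of the binary sequence. Let $\omega_n'$ be obtained from $\omega_n$ by changing the last letter. Changing the last letter commutes with all automorphisms of the binary tree. Therefore, the maps
$$e_i(\omega)=(\omega_n,i),\qquad e_i'(\omega)=(\omega_n',i),\qquad i\in I,$$
from $\Omega$ to $Z$ are $R$-equivariant. By (G2), the sequences occurring in $\Delta$ have finitely many zeros. So for all large $n$ {\it these $2|I|$ maps are injective on $\Delta$, and their images of $\Delta$ are pairwise disjoint.} Fix such an $n$, so large that $m$ divides $|Z|!/2$.

(b) {\it A local homomorphism.} For $\omega\in\Delta$, set
$$K(\omega)=\bigl(e'_{i_1}(\omega),\ldots,e'_{i_{30}}(\omega)\bigr).$$
For $f\in B^\Delta$, let $\lambda(f)\in\Alt(Z)$ send $e_i(\omega)$ to $e_{i\overline{f(\omega)}}(\omega)$ for all $\omega\in\Delta$ and $i\in I$, and fix the other points. For $\pi\in\Alt(\Delta)$, let $\tilde\pi\in\Alt(Z)$ send $e_1'(\omega)$ to $e_1'(\omega\pi)$ for all $\omega\in\Delta$, and fix the other points. Define a map $\Phi:D_\Delta R\to U(Z)$ by
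\begin{equation}\label{Phi}
\Phi(f\pi\tau)=\Bigl(\prod_{\omega\in\Delta}f(\omega)_{K(\omega)}\Bigr)\cdot\lambda(f)\,\tilde\pi\,\tau .
\end{equation}

The tuples $K(\omega)$, the support of $\lambda(f)$, and the support of $\tilde\pi$ are pairwise disjoint. Hence $\Phi$ is a homomorphism on $D_\Delta$. It is also a homomorphism on $R$. By the equivariance of the maps $e_i$ and $e_i'$,
$$\Phi(\tau d\tau^{-1})=\Phi(\tau)\Phi(d)\Phi(\tau)^{-1}\quad\text{whenever }d,\ \tau d\tau^{-1}\in D_\Delta.$$
It follows that $\Phi(gg')=\Phi(g)\Phi(g')$ for $g,g'\in\Sigma$, and that $\Phi$ is a homomorphism on $D_\Delta\rtimes\Alt(X)$.

Send each free generator of $F$ to the $\Phi$-image of its value in $W(X)$. This defines a homomorphism $F\to U(Z)$. It takes every word of length at most $r$ to the $\Phi$-image of its value.

(c) {\it This homomorphism is onto.} Its image $P$ contains $\Phi(\Sigma)$. So $P$ contains $\Phi(R)$, the group $\Alt(e_1'(\Delta_0))$, and the elements
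$$u_b=b_{K(\omega_0)}\,\lambda_b,\qquad b\in B,$$
where $\lambda_b$ is the value of $\lambda$ on the lamp $b$ placed at $\omega_0$.

By Lemma \ref{Standard}(1), there is a largest set $Z_1$ with $e_1'(\Delta_0)\subset Z_1\subset Z$ and $\Alt(Z_1)\leq P$. It meets its translates by the generators of $R$, so it is $R$-invariant. Hence $Z_1\supset\Omega_n\times\{1\}$.

The tuple $K(\omega_0)$ avoids $\Omega_n\times\{1\}$. Thus, $u_b$ conjugates $\Alt(\Omega_n\times\{1\})$ to the alternating group of the set $(\Omega_n\times\{1\})\lambda_b$. This set meets $Z_1$ and contains $e_{\bar b}(\omega_0)$. Therefore $Z_1$ meets $\Omega_n\times\{i\}$ for every $i\in I$, and $Z_1=Z$ by $R$-invariance.

So $\Alt(Z)\leq P$. Then $b_{K(\omega_0)}=u_b\lambda_b^{-1}\in P$, and conjugating by $\Alt(Z)$ gives all gates. Thus, $P=U(Z)$.

(d) {\it If $g=f\pi\tau\in\Sigma$ is non-trivial, then $\Phi(g)$ is visible.} Put $\sigma=\lambda(f)\tilde\pi\tau$. If $\tau\neq1$, take $\omega\in\Delta$ with $\omega\tau\in\Delta\setminus\{\omega\}$. Then $\sigma$ sends $e_1(\omega)$ to a point $e_i(\omega\tau)\neq e_1(\omega)$. If $\tau=1$ and $f(\omega)\neq1$, then $\sigma$ moves $e_1(\omega)$ by the choice of $I$. If $\tau=1$ and $f=1$, then $\sigma$ moves a point of $e_1'(\Delta)$. In each case the moved point lies outside all tuples appearing in (\ref{Phi}).

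(e) {\it Conclusion.} Set $X'=X_Z$, and mark $W(X')$ by the composition $F\to U(Z)\to W(X')$, where the second map is $\Psi$. Statement (1) follows from (b), (d), and Theorem \ref{Quotient}(iii). Composing instead with the projection $U(Z)\to\Alt(Z)$ gives the last assertion of the theorem.

For (2), observe that the values of the words $v_j$ lie in $C^\Delta\rtimes\Alt(X)$. On this group $\Psi\Phi$ is a homomorphism, and its image lies in $W_C(X')$ by Theorem \ref{Quotient}(i),(ii). We must show that it is injective. Suppose that $\Psi\Phi(f\tau)=1$. Projecting to $\Alt(X')$, we get $\lambda(f)\tau=1$ in $\Alt(Z)$. Since $\lambda(f)$ preserves the $\Omega_n$-coordinate, $\tau=1$ and $\lambda(f)=1$. Now $\Psi\Phi(f)$ is a lamp configuration. By Theorem \ref{Quotient}(ii), it takes the value $f(\omega)$ at every point $(x,o)$ with $x(p_{K(\omega)})=0$. Hence $f=1$.
\end{proof}

\section{Applications}\label{SectionApplications}

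In this section we prove Theorems \ref{Main} and \ref{Decidable}. The first lemma provides a starting point with two generators.

\begin{lemma}\label{TwoGenerators}
If $|Z|$ is a sufficiently large prime, then $U(Z)$ is generated by two elements.
\end{lemma}

\begin{proof}
Let $\beta_1,\ldots,\beta_l$ generate $B$, and let $p$ be an odd prime that divides none of their orders. Take a $|Z|$-cycle $\sigma_1$, a $p$-cycle $\sigma_2$, and pairwise disjoint $30$-tuples $K_1,\ldots,K_l$ outside the support of $\sigma_2$. The group $\langle\sigma_1,\sigma_2\rangle$ is transitive of prime degree, hence primitive. It contains a $p$-cycle with $p\leq|Z|-3$, so it equals $\Alt(Z)$ by Jordan's theorem \cite[Theorem 3.3E]{DM}.

Set $\gamma=\prod_j(\beta_j)_{K_j}$ and $P=\langle\sigma_1,\sigma_2\gamma\rangle$. The elements $\sigma_2$ and $\gamma$ commute and have coprime orders. Hence $P$ contains $\gamma$ and $\Alt(Z)$. The subgroup $B_0=\{b\in B:b_K\in P\}$ is therefore independent of $K$. Conjugation by $\gamma$ shows that it is normal in $B$.

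Given $i$ and $j$, choose $\sigma\in\Alt(Z)$ that takes $K_i$ to $K_j$ and moves the other tuples off $K_1\cup\cdots\cup K_l$. Then $[\gamma^\sigma,\gamma]=[\beta_i,\beta_j]_{K_j}$. So $B/B_0$ is abelian, and $B_0=B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
(a) {\it Choice of $C$.} The group $H/[H,H]$ is finite. Let $k\geq5$ be a multiple of its order, and let $C$ be the normal closure of $\Alt(k)$ in $H^k\rtimes\Alt(k)$. Being generated by perfect groups, $C$ is perfect. It is the kernel of the homomorphism onto $H/[H,H]$ given by the product of the coordinates. Hence it has finite index and contains the diagonal copy of $H$. Thus, $C$ satisfies the standing assumptions of Section \ref{SectionLamps}. (If $H$ is trivial, we may simply take $C=1$.)

(b) {\it A set of marked groups.} Let $F$ be the free group of rank two, and let $c_1,\ldots,c_q$ generate $C$. By Lemma \ref{TwoGenerators}, there is a marking $F\to U(Z)$. Fix a tuple $K$ and words $v_j\in F$ representing the gates $(c_j)_K$.

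Let $\mathcal M$ be the set of all marked groups $W(X)$ in which the words $v_j$ represent elements of $W_C(X)$ and $c_j\mapsto v_j$ defines an embedding of $C$. By Theorem \ref{Quotient}, $\mathcal M$ is non-empty. If we apply Theorem \ref{Approximation} to a member of $\mathcal M$, with $r$ at least the length of every $v_j$, we obtain another member of $\mathcal M$.

The closure $\overline{\mathcal M}$ is a non-empty compact metrizable space. In each of its members the words $v_j$ satisfy exactly the relations of $C$, so each member contains $H$. By the last assertion of Theorem \ref{Approximation}, each member is a limit of finite alternating groups.

(c) {\it Open conditions.} Consider the following countable family of conditions on a marked group $G$.
\begin{enumerate}
\item[(O1)] For $w\in F$: the word $w$ has finite order in $G$.
\item[(O2)] For $j\geq1$: for some $n\geq1$, the ball of radius $n$ in $G$ has fewer than $e^{n/j}$ elements.
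\item[(O3)] For a finite group $M$: the group $M$ embeds into $G$.
\item[(O4)] For a finite group $M$ and maps $u,u':M\to F$: either one of $u$, $u'$ fails to define an embedding of $M$ into $G$, or there is $t\in G$ with $u(g)^t=u'(g)$ in $G$ for all $g\in M$.
\end{enumerate}
Whenever one of these conditions holds, this is certified by finitely many equalities and inequalities between words. So each condition is open.

We claim that {\it each of them holds on a dense subset of $\mathcal M$.} Conditions (O1) and (O2) hold on all of $\mathcal M$ by Proposition \ref{Growth}. Condition (O3) is dense by Theorem \ref{Approximation}, since $M$ embeds into $\Alt(X')$ when $|X'|\geq|M|+2$.

For (O4), take a member $W(X)$ of $\mathcal M$ in which both $u$ and $u'$ are embeddings. Let $r$ be any integer that exceeds the lengths of the words $v_j$ and of the words certifying that $u$ and $u'$ are embeddings. Let $W(X')$ be given by Theorem \ref{Approximation}. There $u(M)$ and $u'(M)$ are still copies of $M$, and their non-trivial elements are free. By Proposition \ref{FreeSubgroups}(1), there are words $t_1,t_2\in F$ such that $u(M)^{t_1}$ and $u'(M)^{t_2}$ generate a finite subgroup $E$ of $W(X')$.

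Represent the elements of $E$ by words. Choose $r'\geq r$ that exceeds the lengths of these words, of the relations forming the multiplication table of $E$, and of the relations identifying each $u(g)^{t_1}$ and each $u'(g)^{t_2}$ with one of these words. Apply Theorem \ref{Approximation} to $W(X')$, with radius $r'$ and $m=2|E|$. In the resulting group $W(X'')$ the chosen words form a copy of $E$ whose non-trivial elements are free. By Proposition \ref{FreeSubgroups}(2), the isomorphism $u(g)^{t_1}\mapsto u'(g)^{t_2}$ is induced by an inner automorphism of $W(X'')$. So $W(X'')$ satisfies (O4). It belongs to $\mathcal M$ and has the same relations of length at most $r$ as $W(X)$. The claim is proved.

(d) {\it The group $G$.} By the Baire theorem, some $G\in\overline{\mathcal M}$ satisfies all the conditions (O1)--(O4). By (b), it contains $H$ and has property (iii). By (O3) and (O4), it has property (ii); in particular, it is infinite. By (O1), it is a torsion group.

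The growth function is submultiplicative, so (O2) implies that $G$ has subexponential growth. An infinite finitely generated torsion group is not virtually nilpotent. Hence the growth of $G$ is not polynomial, by Gromov's theorem \cite{Gromov}. This gives (i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{Decidable}]
Take $C=1$, so that $\mathcal M$ consists of all groups $W(X)$ marked by two generators. The group $\mathcal G$ has solvable word problem and acts computably on $\mathcal O$. Hence the groups $W(X)$ have solvable word problem, uniformly in $X$. The generating pairs of these groups can be enumerated, by searching for words that express the explicit generators from Remark \ref{Generation}. The conditions (O1)--(O4) and their finite certificates can be enumerated as well.

Suppose that a member $W_k$ of $\mathcal M$ and a radius $r_k$ have been found. Search for a member $W_{k+1}$ with the same relations of length at most $r_k$, together with a certificate for the $k$-th condition in $W_{k+1}$. The search terminates by step (c) above. Choose $r_{k+1}>r_k$ larger than the lengths of all relations and non-relations in this certificate.

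The sequence $W_k$ converges to a group $G\in\overline{\mathcal M}$ that satisfies all the conditions. A word of length at most $r_k$ is trivial in $G$ if and only if it is trivial in $W_k$, so the word problem is solvable. Since $G$ is a torsion group, the order of an element can then be computed. By Proposition \ref{Consequences}(1), this solves the conjugacy problem.
\end{proof}

\end{document}
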